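\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
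\newcommand{\actson}{\curvearrowright}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ent}{\mathfrak{h}}
\newcommand{\tdiss}{t_{\mathrm{diss}}}

\begin{document}

\begin{center}
{\Large\bf The ergodicity threshold for nonsingular Bernoulli actions\\[0.5ex] of nonamenable groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We give a necessary and sufficient condition for the ergodicity of a nonsingular Bernoulli action $G \actson (X,\mu)$ of an arbitrary nonamenable group, under the usual assumption that the marginals have uniformly bounded densities. Let $\vphi(g)$ be Kakutani's infinite product for the measures $\mu$ and $g\mu$. If $\sum_g \vphi(g)^s$ diverges for some $s>1$, the action is weakly mixing and nonamenable. In all other cases, including the critical one, it is dissipative. We also find the exact point of the phase transition for the nonsingular Gaussian actions given by $L^2$-cocycles of nonamenable groups.
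\end{abstract}

\section{Introduction}

A family $(\mu_g)_{g \in G}$ of equivalent probability measures on a standard Borel space $X_0$, indexed by a countable group $G$, defines the \emph{Bernoulli action} $G \actson (X,\mu) = \prod_{g \in G}(X_0,\mu_g)$, $(g \cdot x)_h = x_{g^{-1}h}$. By Kakutani's theorem \cite{Ka48}, this action is nonsingular precisely when all the products
\begin{equation}\label{eq.phi}
\vphi(g) = \prod_{h \in G} \int_{X_0} \sqrt{d\mu_h \, d\mu_{gh}}
\end{equation}
are nonzero. One would like an equally explicit test for ergodicity. We provide such a test for all nonamenable groups, assuming that for some $M \geq 1$,
\begin{equation}\label{eq.bounded}
M^{-1} \leq d\mu_g / d\mu_e \leq M \quad\text{for all $g \in G$.}
\end{equation}
When $X_0 = \{0,1\}$, this is the assumption of \cite{VW17} that $\mu_g(0)$ stays away from $0$ and $1$.

The first general criteria are due to Vaes and Wahl \cite{VW17}, who related Bernoulli actions to $1$-cocycles $c : G \to \ell^2(G)$. Under \eqref{eq.bounded}, the quantities $-\log\vphi(g)$ and $\|c_g\|^2$ are comparable. Put
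\begin{equation}\label{eq.delta}
\delta(\mu) = \inf \Bigl\{ s > 0 \Bigm| \sum_{g \in G} \vphi(g)^s < +\infty \Bigr\} \in [0,+\infty] \; .
\end{equation}
The first moment estimate in \cite[Proposition 4.1]{VW17} shows that the action is dissipative when $\delta(\mu) < 1$. The same proposition gives conservativeness when $\delta(\mu)$ exceeds a large constant. Under growth hypotheses of this kind, weak mixing was proven and the Krieger type was determined by Bj\"orklund, Kosloff and Vaes \cite{BKV19} for two point bases, and by Berendschot and Vaes \cite{BV20} for general bases.

A phase transition takes place in between. Its existence was shown by Arano, Isono and Marrakchi \cite{AIM19} for Gaussian actions and by Berendschot \cite{Be22} for Bernoulli actions. Both papers locate the transition for families that are built from an action on a tree, where the Radon-Nikodym cocycle is a tree indexed random walk and \cite{LP92} applies. Even for those families, the behavior at the critical value is left open in \cite[Theorem A]{AIM19}.

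Our main result, Theorem \ref{thm.main}, says that the first moment bound is sharp for every nonamenable group and every family of marginals satisfying \eqref{eq.bounded}:
\begin{enumerate}
\item if $\delta(\mu) > 1$, then $G \actson (X,\mu)$ is weakly mixing and nonamenable in the sense of Zimmer;
\item if $\delta(\mu) \leq 1$, then $G \actson (X,\mu)$ is dissipative.
\end{enumerate}
The group need not be finitely generated, and it may be a torsion group.

For the first statement, we replace the branches of a tree by the paths of a random walk on $G$. The main difficulty is to find a random walk whose entropy accounts for the whole exponent $\delta(\mu)$. In Proposition \ref{prop.entropy}, we alternate uniform elements of a large sphere for $-\log\vphi$ with comparatively short random words. The spectral gap of the regular representation makes it possible to read off the first step approximately from the cocycle of the whole product, so that almost no entropy is lost. A fractional moment estimate along the paths then yields conservativeness in Theorem \ref{thm.conservative}.

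The second statement is new when $\delta(\mu) = 1$, and is an analogue of the absence of infinite clusters in critical percolation on nonamenable groups \cite{BLPS99}. We view $G$ as an electrical network and take the closure $\Omega$ of the set of unit currents. Lemma \ref{lem.area} shows that three noncollinear points of $\Omega$ have a ``center'' in $\ell^1(G)$. This allows us to argue as Adams did for trees in \cite{Ad90}.

We also obtain the following.
\begin{itemize}
\item In Corollary \ref{cor.index}, we compute the ergodic index: the diagonal action on $X^m$ is ergodic if and only if $m < \delta(\mu)$. For the action of $\F_2$ in \cite[Proposition 7.5]{VW17}, this means $m \leq 173$; see Example \ref{ex.free}.
\item In Theorem \ref{thm.gaussian}, we prove the equality $\tdiss(\al) = 2\sqrt{2\delta(\al)}$, whose validity beyond trees is left open in \cite{AIM19}, for all affine isometric actions $\al$ of nonamenable groups whose linear part is contained in a multiple of the regular representation. We also settle the critical case of \cite[Theorem A]{AIM19}.
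\item Examples \ref{ex.Z} and \ref{ex.unbounded} show that the criterion fails for $G = \Z$, and that it fails for nonamenable groups if \eqref{eq.bounded} is omitted.
\end{itemize}

\section{Preliminaries and notations}

For a nonsingular action $G \actson (X,\mu)$ on a probability space, we write $\om_g = d(g\mu)/d\mu$. We call the action \emph{conservative} if $\sum_g \om_g = +\infty$ a.e.\ and \emph{dissipative} if $\sum_g \om_g < +\infty$ a.e. For essentially free actions, this agrees with the definitions through wandering sets (see \cite[Section 2.1]{BKV19}). The action is \emph{weakly mixing} if its product with every ergodic probability measure preserving (pmp) action is ergodic. For a nonsingular Bernoulli action,
$$\om_g(x) = \prod_{h \in G} \frac{d\mu_{g^{-1}h}}{d\mu_h}(x_h) \quad\text{and}\quad \int_X \sqrt{\om_g} \, d\mu = \vphi(g) = \vphi(g^{-1}) \; .$$
If \eqref{eq.bounded} holds, a change of one coordinate multiplies every $\om_g(x)$ by at most $M^4$. By Kolmogorov's zero-one law, the action is then either conservative or dissipative.

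For $g,k \in G$ and $\theta \in [0,1]$, put
$$D_\theta(g,k) = -\log \int_{X_0} (d\mu_k/d\mu_g)^\theta \, d\mu_g \; .$$
The \emph{$\theta$-tilt from $\mu_g$ to $\mu_k$} is the probability measure $\exp(D_\theta(g,k)) \, (d\mu_k/d\mu_g)^\theta \, d\mu_g$. Under this measure, $\log(d\mu_k/d\mu_g)$ has mean $-\partial_\theta D_\theta(g,k)$ and variance $-\partial_\theta^2 D_\theta(g,k)$. Sections \ref{sec.entropy} and \ref{sec.conservative} only use the following two properties, which Gaussian marginals have as well.

\begin{definition}
We call the family $(\mu_g)$ \emph{quadratic} if there are vectors $f_g$ in a separable real Hilbert space $K$ and a constant $C_0$ such that, writing $d(g,k) = \|f_g - f_k\|$, we have
\begin{gather}
C_0^{-1} \, d(g,k)^2 \leq -\partial_\theta^2 D_\theta(g,k) \leq C_0 \, d(g,k)^2 \; , \label{eq.Q1}\\
\Bigl| D_\theta(g_0,g_n) - \sum_{i=1}^n D_\theta(g_{i-1},g_i) \Bigr| \leq C_0 \sum_{i \neq j} d(g_{i-1},g_i) \, d(g_{j-1},g_j) \label{eq.Q2}
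\end{gather}
for all $\theta \in [0,1]$, all $n \geq 1$ and all $g,k,g_0,\ldots,g_n \in G$.
\end{definition}

Since $D_0 = D_1 = 0$, it follows from \eqref{eq.Q1} that $0 \leq D_\theta \leq C_0 d^2$, that $|\partial_\theta D_\theta| \leq C_0 d^2$ and that $D_{1/2} \geq d^2/(8C_0)$.

\begin{lemma}\label{lem.quadratic}
If \eqref{eq.bounded} holds, the family $(\mu_g)$ is quadratic, with $K = L^2_\R(X_0,\mu_e)$, $f_g = d\mu_g/d\mu_e$ and with $C_0$ only depending on $M$.
\end{lemma}
\begin{proof}
All constants in this proof only depend on $M$. The tilts have densities w.r.t.\ $\mu_e$ that are bounded above and below. So the variance $-\partial_\theta^2 D_\theta(g,k)$ is comparable to the minimum of $\|\log(f_k/f_g) - t\|^2$ over $|t| \leq 2\log M$, and hence to the minimum of $\|f_k - e^t f_g\|^2$. Taking $t=0$ gives the upper bound in \eqref{eq.Q1}. Since $f_g$ and $f_k$ have integral $1$, we have $|1-e^t| \leq \|f_k - e^t f_g\|$. Thus $d(g,k) \leq (1+M)\|f_k - e^t f_g\|$, which gives the lower bound.

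Put $\psi(u,v) = (1-\theta)u + \theta v - u^{1-\theta}v^\theta$. Its gradient vanishes on the diagonal, so that $|\nabla\psi(u,v)| \leq C|u-v|$ on $[M^{-1},M]^2$. Also, $\exp(-D_\theta(g,k)) = 1 - \int \psi(f_g,f_k)\,d\mu_e \geq M^{-1}$. By the Cauchy-Schwarz inequality,
$$|D_\theta(g',k') - D_\theta(g,k)| \leq C \, r \, (d(g,k) + r) \quad\text{whenever}\quad d(g,g') + d(k,k') \leq r \; .$$
Write $d_i = d(g_{i-1},g_i)$ and $T = \sum_i d_i$. Choose $j$ with $d_j$ maximal and put $r = T - d_j$. Then $|D_\theta(g_0,g_n) - D_\theta(g_{j-1},g_j)| \leq CrT$, while the terms $D_\theta(g_{i-1},g_i)$ with $i \neq j$ sum to at most $Cr^2 \leq CrT$. Since $rT \leq T^2 - \sum_i d_i^2$, we get \eqref{eq.Q2}.
\end{proof}

Let $(\mu_g)$ be a quadratic family whose Bernoulli action is nonsingular. Denote by $\lambda$ the left regular representation, on $\ell^2(G)$ and on $\ell^2(G,K)$. We put
$$c_g(h) = f_{g^{-1}h} - f_h \;\; , \quad \ell_\theta(g) = \sum_{h \in G} D_\theta(h,g^{-1}h) \quad\text{and}\quad \ell(g) = \ell_{1/2}(g) = -\log\vphi(g) \; .$$
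Then $\|c_g\|^2/(8C_0) \leq \ell(g) \leq C_0\|c_g\|^2$ and $c : G \to \ell^2(G,K)$ is a $1$-cocycle: $c_{gk} = c_g + \lambda_g c_k$. Note that $\ell_\theta(g^{-1}) = \ell_{1-\theta}(g)$. For $v \in \ell^2(G,K)$, we denote by $|v| \in \ell^2(G)$ the function $h \mapsto \|v(h)\|$.

We write $H$, $I$ and $\KL$ for Shannon entropy, mutual information and relative entropy. Given a finitely supported probability measure $\nu$ on $G$, we take independent $Y_1,Y_2,\ldots$ with law $\nu$ and put $Z_n = Y_1 \cdots Y_n$ and $Z_0 = e$. The asymptotic entropy is $\ent(\nu) = \lim_n H(Z_n)/n$. By \cite[Theorem 2.1]{KV83}, we have $-\frac1n \log \nu^{*n}(Z_n) \to \ent(\nu)$ almost surely.

\section{Random walks of almost maximal entropy}\label{sec.entropy}

In this section and the next, $G$ is nonamenable and $(\mu_g)$ is a quadratic family whose Bernoulli action is nonsingular. By Kesten's theorem \cite{Ke59}, we can fix a finitely supported symmetric probability measure $\kappa$ on $G$ with $\rho := \|\lambda(\kappa)\| < 1$. For a finitely supported probability measure $\nu$, we write $m_\nu = \sum_g \nu(g) \, |c_g| \in \ell^2(G)$.

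\begin{proposition}\label{prop.entropy}
Assume that $\delta(\mu) < +\infty$ and put $S_r = \{g \in G \mid r \leq \ell(g) < r+1\}$. There is a constant $C$ such that, whenever $r$ is large enough and $S_r \neq \emptyset$, there exists a finitely supported symmetric probability measure $\nu$ on $G$ with $\|\lambda(\nu)\| \leq \rho$ and
$$\|m_\nu\| \leq C \;\; , \qquad \Bigl|\sum_{g} \nu(g)\ell(g) - r\Bigr| \leq C r^{5/6} \;\; , \qquad \ent(\nu) \geq \log|S_r| - C r^{5/6} \; .$$
\end{proposition}

We first record how the spectral gap separates the increments of the cocycle along a random walk.

\begin{lemma}\label{lem.increments}
Let $\nu$ be finitely supported and symmetric with $\|\lambda(\nu)\| \leq \rho$. Put $v_j = c_{Z_j} - c_{Z_{j-1}}$. Then,
$$\E|v_j| = \lambda(\nu)^{j-1} m_\nu \quad\text{and}\quad \E\langle |v_i|,|v_j| \rangle \leq \rho^{j-i-1} \|m_\nu\|^2 \quad\text{for $i<j$.}$$
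In particular, $\|\E|c_{Z_n}|\| \leq \|m_\nu\|/(1-\rho)$ and $\E\|c_{Z_n}\|^2 \leq n \bigl( \E\|c_{Y_1}\|^2 + 2\|m_\nu\|^2/(1-\rho) \bigr)$.
\end{lemma}
\begin{proof}
The first formula holds because $v_j = \lambda_{Z_{j-1}} c_{Y_j}$. For $i<j$, the vectors $\lambda_{Z_i}^{-1}|v_i| = |c_{Y_i^{-1}}|$ and $\lambda_{Z_i}^{-1}|v_j|$ are independent, with means $m_\nu$ and $\lambda(\nu)^{j-i-1}m_\nu$. The last two estimates follow by summation.
\end{proof}

In the following proof, a few randomly sampled coordinates of a vector determine an envelope for almost all of its coordinates. This is related to the fingerprints of the container method \cite{BMS15} and to the pinning lemma of \cite{Mo08}.

\begin{proof}[Proof of Proposition \ref{prop.entropy}]
The letter $C$ denotes constants that do not depend on $r$, nor on the integer $n$ below. Write $S = S_r$. This set is symmetric, and $\log|S| \leq Cr$ because $\delta(\mu) < +\infty$. For all $g \in S$, we have $1 \leq r/C \leq \|c_g\|^2 \leq Cr$.

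Put $t = \lceil r^{5/6} \rceil$. Take independent random elements $k,a,k'$, where $a$ is uniform on $S$ and where $k,k'$ have law $\kappa^{*t}$. Let $\nu$ be the law of $kak'$. It is symmetric and $\|\lambda(\nu)\| \leq \rho$. By Lemma \ref{lem.increments} applied to $\kappa$, we have $\|\E|c_k|\| \leq C$ and $\E\|c_k\|^2 \leq Ct$. Therefore,
$$\|m_\nu\| \leq \|\E|c_k|\| + \rho^t \, \E\|c_{ak'}\| \leq C \; .$$
Applying \eqref{eq.Q2} in every coordinate, we get that
$$|\ell(kak') - \ell(k) - \ell(a) - \ell(k')| \leq 2C_0 \bigl( \langle |c_{k^{-1}}|,|c_a| \rangle + \langle |c_{a^{-1}}|,|c_{k'}| \rangle + \|c_k\| \, \|c_{k'}\| \bigr) \; .$$
Taking expectations gives $|\E\,\ell(kak') - r| \leq Ct$.

It remains to estimate the entropy. Fix $n \geq 0$ and take the $\nu$-random walk $(Z_j)$ independent of $k,a,k'$. Put $U = k'Z_n$. Since $Z_{n+1}$ has the same law as $kaU$,
$$H(Z_{n+1}) \geq H(aU) = H(a) + H(U) - H(a \mid aU) \geq \log|S| + H(Z_n) - H(a \mid aU) \; .$$
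So it suffices to prove that
\begin{equation}\label{eq.goal}
H(a \mid aU) \leq C r^{5/6} \; .
\end{equation}
The element $aU$ determines the vector
$$y = c_{aU} = c_a + \lambda_a c_{k'} + w \quad\text{where}\quad w = \lambda_{ak'} c_{Z_n} \; .$$
We recover $c_a$ approximately from $y$ and a small amount of extra information.

\medskip
{\bf Step 1: the extra information.} Define the probability measure $p_a = |c_a|^2/\|c_a\|^2$ on $G$. Put $N = \lceil r^{1/3} \rceil$. Conditionally on all the random elements above, let $h_1,\ldots,h_N$ be independent with law $p_a$. By the chain rule,
$$\sum_{j=0}^{N-1} I(a \, ; h_{j+1} \mid h_1,\ldots,h_j) \leq H(a) \leq Cr \; .$$
Fix $j < N$ for which the corresponding term is at most $Cr^{2/3}$. Put $T = (h_1,\ldots,h_j)$ and let $q$ be the conditional law of $h_{j+1}$ given $T$. Our choice of $j$ means that
\begin{equation}\label{eq.q}
\E \KL(p_a \,\|\, q) \leq C r^{2/3} \; .
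\end{equation}

\medskip
{\bf Step 2: we have $I(a \, ; T \mid aU) \leq Cr^{5/6}$.} Given $(a,aU)$, the law of $T$ is $p_a^{\otimes j}$. So for every measure $\sigma$ on $G$ of mass at most $1$ that is a function of $aU$, we have
$$I(a \, ; T \mid aU) \leq N \; \E\KL(p_a \,\|\, \sigma) \; .$$
Put $\zeta = (\sum_{g \in S} |c_g|^2)^{1/2}$, so that $1 \leq \|\zeta\| \leq e^{Cr}$. Put $z = \min(|y|,\zeta)$ and take
$$\sigma = \frac12 \Bigl( \frac{z^2}{1+\|z\|^2} + \frac{\zeta^2}{\|\zeta\|^2} \Bigr) \; .$$
We first bound $\|z\|$. Choose an integer $n_0 \leq Cr$ with $\rho^{n_0}\|\zeta\| \leq 1$. Write $y = y_1 + y_2$, where $y_1$ is the value of the cocycle at $ak'Z_{\min(n,n_0)}$. By Lemma \ref{lem.increments}, we have $\E\|y_1\|^2 \leq Cr^2$ and $\|\E|y_2|\| \leq C\rho^{n_0}$. Since $z \leq |y_1| + \min(|y_2|,\zeta)$, it follows that
$$\E\|z\|^2 \leq 2\,\E\|y_1\|^2 + 2 \langle \E|y_2|,\zeta \rangle \leq Cr^2 \; .$$
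Call $h \in G$ bad if $|\lambda_a c_U|(h) > |c_a|(h)/2$. If $h$ is not bad, then $z(h) \geq |c_a|(h)/2$ and thus $p_a(h) \leq 8(1+\|z\|^2)\sigma(h)$. For all $h$, we have $p_a(h) \leq 2\|\zeta\|^2\sigma(h)$. The $p_a$-measure of the bad set is at most $2\langle |c_a|,\lambda_a|c_U| \rangle / \|c_a\|^2$. Its expectation is at most $Cr^{-1/2}$, because $U$ is independent of $a$ and $\|\E|c_U|\| \leq C$. Altogether,
$$\E\KL(p_a \,\|\, \sigma) \leq \log(8(1+Cr^2)) + Cr^{-1/2}\log(2\|\zeta\|^2) \leq Cr^{1/2} \; ,$$
and Step 2 follows.

\medskip
{\bf Step 3: we have $H(a \mid aU,T) \leq Cr^{5/6}$.} Put $\xi = \rho^{-t}\sqrt{q} \in \ell^2(G)$. Let $\Pi : \ell^2(G,K) \to \ell^2(G,K)$ be the map that applies, in each coordinate $h$, the nearest point projection onto the ball of radius $\xi(h)$ around $0 \in K$. This map is $1$-Lipschitz in every coordinate. In particular, $|\Pi(c_a+w) - \Pi(c_a)| \leq \min(|w|,2\xi)$. We get that
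\begin{equation}\label{eq.three}
\|\Pi(y) - c_a\|^2 \leq 3\|c_{k'}\|^2 + 6\langle |w|,\xi \rangle + 3\|c_a\|^2 \; p_a(\{|c_a| > \xi\}) \; .
\end{equation}
The first term has expectation at most $Ct$. The conditional expectation of $|w|$ given $(a,T)$ equals $\lambda_a \lambda(\kappa)^t \, \E|c_{Z_n}|$ and has norm at most $C\rho^t$. Since $\xi$ is a function of $T$ and $\|\xi\| = \rho^{-t}$, the second term has expectation at most $C$.

On the set $\{|c_a| > \xi\}$, we have $\log(p_a/q) \geq 2t\log(1/\rho) - \log(Cr) \geq t/C$ for large $r$. Also, $\sum_h p_a(h)\log_+(p_a(h)/q(h)) \leq \KL(p_a \,\|\, q) + 1$. By \eqref{eq.q} and Markov's inequality, the third term in \eqref{eq.three} has expectation at most $Cr \cdot r^{2/3}/t$. Hence $\E\|\Pi(y) - c_a\|^2 \leq Cr^{5/6}$.

Choose $b \in S$, as a function of $(aU,T)$, such that $\|\Pi(y) - c_b\|$ is minimal. Then $\|c_{b^{-1}a}\| = \|c_a - c_b\| \leq 2\|\Pi(y) - c_a\|$. Put $s = \delta(\mu)+1$. Comparing the law of $b^{-1}a$ with the probability measure proportional to $\vphi^s$, we find that
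$$H(a \mid aU,T) \leq H(b^{-1}a) \leq s \; \E\,\ell(b^{-1}a) + \log \sum_{g \in G} \vphi(g)^s \leq Cr^{5/6} \; .$$

Adding the estimates of Steps 2 and 3, we obtain \eqref{eq.goal}.
\end{proof}

\section{A sharp criterion for conservativeness}\label{sec.conservative}

\begin{theorem}\label{thm.conservative}
Let $G$ be nonamenable and let $G \actson (X,\mu)$ be a nonsingular Bernoulli action given by a quadratic family. If $\delta(\mu) > 1$, the action is not dissipative.
\end{theorem}

We tilt $\mu$ along a random path and show that the averages of the tilted measures are uniformly integrable. The fractional moment method that we use comes from multiplicative cascades and branching random walks \cite{KP76,Bi92}. The estimate \eqref{eq.green} is a version of the relation between Green function and entropy in \cite{BHM08}.

\begin{proof}
First assume that $\delta(\mu) = +\infty$. There are then $r_n \geq 1$ and finite sets $B_n \subset \{\ell \leq r_n\}$ with $r_n^{-1}\log|B_n| \to +\infty$. By \eqref{eq.Q1}, the mean and the variance of $\log\om_g$ are bounded in absolute value by a multiple of $\ell(g)$. By Jensen's inequality,
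$$\log \sum_{g \in B_n} \om_g \geq \log|B_n| - \frac{1}{|B_n|}\sum_{g \in B_n} |\log\om_g| \; .$$
The last average has integral $O(r_n)$. So the left hand side tends to infinity in measure and the action is conservative.

From now on, assume that $1 < \delta(\mu) < +\infty$.

\medskip
{\bf Step 1: choice of the parameters.} Fix $\gamma > 0$ with $1+3\gamma < \delta(\mu)$. There are arbitrarily large $r$ with $\log|S_r| \geq (1+3\gamma)r$. For such an $r$, take $\nu$ as in Proposition \ref{prop.entropy}. Put $L(\theta) = \E\,\ell_\theta(Y_1)$ and $s = L(1/2)$. By taking $r$ large, we can make $s$ as large as we want, while $\ent(\nu) \geq (1+2\gamma)s$. The constants $C$, $C_1$, $\eta$ and $p$ below do not depend on $r$.

By symmetry of $\nu$, we have $L(\theta) = L(1-\theta)$, so that $L'(1/2) = 0$. By \eqref{eq.Q1}, there is a $C_1$ with $s/C_1 \leq -L'' \leq C_1 s$. Fix $0 < \eta \leq 1/4$ with $2C_1\eta \leq \gamma$ and put
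$$\theta = 1/2 + \eta \;\; , \quad \theta' = 1/2 + 2\eta \;\; , \quad p = 1 - \theta/\theta' \in [\eta,1) \; .$$
Then $L(\theta') \geq s - 2C_1\eta^2 s \geq s - \gamma p s$ and
\begin{equation}\label{eq.L}
L(1/2) - L(\theta) \geq \frac{\eta^2 s}{2C_1} \;\; , \qquad L(\theta) - (1-p)L(\theta') \leq p(1+\gamma)s \; .
\end{equation}
Put $\Delta = D_\theta - (1-p)D_{\theta'}$. The density of the $\theta$-tilt from $\mu_g$ to $\mu_k$ has norm $\exp\Delta(g,k)$ in $L^{1/(1-p)}(X_0,\mu_g)$. In particular, $0 \leq \Delta \leq C_0 d^2$.

Choose a finite nonempty $F \subset G$ such that $\|1_{G \setminus F} \, c_g\| \leq 1$ for all $g$ in the support of $\nu$. For a path $w = (Z_j)_{j \geq 0}$ of the random walk, put $N_j = \bigcup_{i=0}^j Z_i F$. Let $\be_{w,n}$ be the product measure on $X$ whose marginal at $h$ is the $\theta$-tilt from $\mu_h$ to $\mu_{Z_n^{-1}h}$ if $h \in N_n$, and is $\mu_h$ otherwise.

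With $v_j$ as in Lemma \ref{lem.increments}, put $u_j = \sum_{i>j}|v_i|$ and $Q_j = \sum_{i>j}\langle |v_j|,|v_i| \rangle$. Then $Q_j$ is a fixed function of $(Y_j,Y_{j+1},\ldots)$ and $\E Q_j \leq C$. So the ergodic theorem applies to the sequences $Q_j$ and $\ell_\theta(Y_j)$.

\medskip
{\bf Step 2: if $r$ is large enough, then almost surely}
\begin{equation}\label{eq.large}
\lim_n \be_{w,n}\bigl(\{x \in X \mid \om_{Z_n}(x) \geq e^n\}\bigr) = 1 \; .
\end{equation}
Apply \eqref{eq.Q2} to the sequence $(Z_i^{-1}h)_{0 \leq i \leq n}$, whose consecutive distances are $|v_i|(h)$, and sum over $h$. This gives
$$\Bigl| \ell_\theta(Z_n) - \sum_{i=1}^n \ell_\theta(Y_i) \Bigr| \leq 2C_0 \sum_{i=1}^n Q_i \; ,$$
and the same with $1/2$ instead of $\theta$. By the choice of $F$, we have $\|1_{G \setminus N_n} c_{Z_n}\|^2 \leq n + 2\sum_{i=1}^n Q_i$. Using \eqref{eq.Q1} and the concavity of $\ell_\theta$ in $\theta$, the mean of $\log\om_{Z_n}$ under $\be_{w,n}$ is at least
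$$-\partial_\theta\ell_\theta(Z_n) - C_0\|1_{G \setminus N_n} c_{Z_n}\|^2 \; \geq \; \eta^{-1}\bigl(\ell(Z_n) - \ell_\theta(Z_n)\bigr) - C_0\|1_{G \setminus N_n} c_{Z_n}\|^2 \; .$$
By \eqref{eq.L}, almost surely, this is at least $(\eta s/(2C_1) - C)n$ for large $n$. We take $r$ so large that $\eta s/(2C_1) - C \geq 2$. The variance is at most $C_0\|c_{Z_n}\|^2$, which is almost surely $O(n)$. So \eqref{eq.large} follows from Chebyshev's inequality.

\medskip
{\bf Step 3: two paths rarely meet.} Let $(Z'_i)$ be an independent copy of the random walk and let $\Gamma(g)$ be the probability that $gF$ meets $\bigcup_{i \geq 0} Z'_i F$. We claim that if $r$ is large enough, then almost surely
\begin{equation}\label{eq.A}
A(w) := \sup_n \; \sum_{j=0}^n \Gamma(Z_j)^p \, \exp\Bigl( \sum_{h \in N_j} \Delta(h,Z_n^{-1}h) \Bigr) < +\infty \; .
\end{equation}
We have $\Gamma(g) \leq \sum_{i \geq 0} \nu^{*i}(gFF^{-1})$. The terms with $i > j^2$ sum to at most $|F|^2\rho^{j^2}/(1-\rho)$. Denote by $\Gamma_j(g)$ the sum of the other terms. Then
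$$\E\bigl( \Gamma_j(Z_j)/\nu^{*j}(Z_j) \bigr) \leq \sum_{g \in G} \Gamma_j(g) \leq (j^2+1)|F|^2 \; .$$
By the Borel-Cantelli lemma, $\Gamma_j(Z_j) \leq j^4 \nu^{*j}(Z_j)$ for all large $j$. So almost surely,
\begin{equation}\label{eq.green}
\limsup_j \frac1j \log\Gamma(Z_j) \leq -\ent(\nu) \leq -(1+2\gamma)s \; .
\end{equation}

Next, for $j \leq n$, apply \eqref{eq.Q2} to the sequence $Z_0^{-1}h,\ldots,Z_j^{-1}h,Z_n^{-1}h$ and sum over $h \in N_j$. The last distance is at most $u_j(h)$. Writing $b_j = \sum_{h \in N_j} u_j(h)$ and using $0 \leq \Delta \leq C_0 d^2$, we get
\begin{equation}\label{eq.partial}
\sum_{h \in N_j} \Delta(h,Z_n^{-1}h) \leq \sum_{i=1}^j \bigl( \ell_\theta(Y_i) - (1-p)\ell_{\theta'}(Y_i) + 4C_0 Q_i \bigr) + C_0 b_j^2 \; .
\end{equation}
We have $b_j \leq \sum_{0 \leq k \leq j < i} \langle 1_{Z_k F},|v_i| \rangle$. The terms of this sum are uniformly bounded random variables, with expectations $\langle 1_F,\lambda(\nu)^{i-k-1}m_\nu \rangle = O(\rho^{i-k})$. Their $L^4$-norms are thus $O(\rho^{(i-k)/4})$, so that $\sup_j \E b_j^4 < +\infty$. These bounds depend on $\nu$ and $F$, but they suffice to get $b_j^2/j \to 0$ almost surely.

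The right hand side of \eqref{eq.partial} does not depend on $n$. By \eqref{eq.L}, it is almost surely finite for all $j$ and at most $(p(1+\gamma)s + C)j$ for large $j$. In view of \eqref{eq.green}, the claim holds as soon as $p\gamma s > C$. We fix an $r$ for which \eqref{eq.large} and \eqref{eq.A} hold.

\medskip
{\bf Step 4: uniform integrability.} Choose $A_0$ such that $\cW = \{w \mid A(w) \leq A_0\}$ has positive probability. Put $\Lambda_{w,n} = d\be_{w,n}/d\mu$ and
$$W_n(x) = \int_{\cW} \Lambda_{w,n}(x) \, d\bP(w) \; .$$
We prove that $\int_X W_n^{1+p} \, d\mu \leq A_0$. Fix $w \in \cW$. For a second path $w'$, let $j(w')$ be the largest $j \leq n$ such that $Z_j F$ meets $\bigcup_{i=0}^n Z'_i F$. It exists because $Z_0 = Z'_0$. Put
$$W_{n,j} = \int_{\{j(w') = j\}} \Lambda_{w',n} \, d\bP(w') \; .$$
Then $W_n^p \leq \sum_{j=0}^n W_{n,j}^p$ and $\int_X W_{n,j} \, d\mu \leq \Gamma(Z_j)$. Moreover, $W_{n,j}$ does not depend on the coordinates in $N_n \setminus N_j$. In the integral of $\Lambda_{w,n} W_{n,j}^p$, the factors of $\Lambda_{w,n}$ at these coordinates therefore integrate to $1$. H\"older's inequality for the remaining factors gives
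$$\int_X \Lambda_{w,n} \, W_{n,j}^p \, d\mu \leq \exp\Bigl( \sum_{h \in N_j} \Delta(h,Z_n^{-1}h) \Bigr) \, \Gamma(Z_j)^p \; .$$
Summing over $j$ and integrating over $w \in \cW$, we find that $\int_X W_n^{1+p} \, d\mu \leq A_0$.

Put $\cU_n = \{x \in X \mid \sup_g \om_g(x) \geq e^n\}$. By \eqref{eq.large}, we have $\int_{\cU_n} W_n \, d\mu \to \bP(\cW) > 0$. By H\"older's inequality, $\mu(\cU_n)$ stays away from $0$. The sets $\cU_n$ decrease, so that $\sup_g \om_g = +\infty$ on a set of positive measure.
\end{proof}

\section{\boldmath A boundary for groups with positive first $L^2$-Betti number}

The following dissipativity criterion holds for arbitrary nonsingular actions. Given a compact space $\Omega$, we say that a unital positive linear map $\Phi : C(\Omega) \to L^\infty(X,\mu)$ has \emph{constant support} if for every $f \geq 0$, either $\Phi(f) = 0$ or $\Phi(f) > 0$ a.e.

\begin{theorem}\label{thm.boundary}
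Let $G$ be a nonamenable group that admits an unbounded $1$-cocycle $c : G \to \ell^2(G,K)$. There exists a compact metrizable $G$-space $\Omega$ with the following property: if $G \actson (X,\mu)$ is nonsingular and if there is a $G$-equivariant unital positive map $C(\Omega) \to L^\infty(X,\mu)$ with constant support, then $G \actson (X,\mu)$ is dissipative.
\end{theorem}

\subsection{The space of currents}

We use the free currents of an electrical network, see \cite[Chapter 9]{LP16}, and we prove the facts that we need. Choose $l(s) > 0$ for $s \in G \setminus \{e\}$ such that $\sum_s \|c_s\|^2/l(s) < +\infty$. Let $\cG$ be the metric graph with vertex set $G$ and edge set $\cE = G \times (G \setminus \{e\})$, where $(g,s)$ is an interval of length $l(s)$, oriented from $g$ to $gs$. Left translation defines a representation $\pi$ on $\cH = L^2_\R(\cG)$ that is a multiple of the regular representation.

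Let $\cD$ be the space of functions $u : \cG \to \R$ that are absolutely continuous on every closed edge and satisfy $u' \in \cH$. Their derivatives form a closed subspace of $\cH$, consisting of the elements with integral zero along every cycle. For $g \in G$, there is a unique vector $J_g$ in this subspace such that
$$\langle u',J_g \rangle = u(g) - u(e) \quad\text{for all $u \in \cD$.}$$
By uniqueness, $J_{gk} = J_g + \pi(g)J_k$. Testing against functions that are supported in one edge shows that $J_g$ is constant on every edge.

Define the \emph{voltage} $V_{g,k} \in \cD$ by $V_{g,k}' = J_k - J_g$ and $V_{g,k}(g) = 0$. Put $R(g,k) = \|J_k - J_g\|^2 = V_{g,k}(k)$. Let $\chi : \R \to \R$ be bounded and continuous, with primitive $\psi$. Pairing the derivative of $\psi \circ V_{g,k}$ with $J_k - J_g$, we get
\begin{equation}\label{eq.level}
\int_\cG \chi(V_{g,k}) \, (V_{g,k}')^2 = \int_0^{R(g,k)} \chi(t) \, dt \; .
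\end{equation}
This identity extends to bounded Borel functions $\chi$. It says that $V_{g,k}$ maps the measure with density $(V'_{g,k})^2$ to the Lebesgue measure on $[0,R(g,k)]$. An edge on which $V_{g,k}$ has slope $a \neq 0$ contributes the density $|a|$ on its image. Since $\cG$ is connected, it follows that
\begin{equation}\label{eq.max}
0 \leq V_{g,k} \leq R(g,k) \quad\text{and}\quad |V_{g,k}'| \leq 1 \; .
\end{equation}

Define $\Omega$ as the closure of $\{J_g \mid g \in G\}$ in $[-1,1]^\cE$. It is invariant under the affine action of $G$ on $\R^\cE$ given by $g \cdot z = J_g + \pi(g)z$.

\begin{lemma}\label{lem.no-finite}
The action $G \actson \Omega$ has no finite orbit.
\end{lemma}
\begin{proof}
We first show that $J$ is unbounded. Let $(e_i)$ be an orthonormal basis of $K$ and put $F_i(g) = \langle c_g(e),e_i \rangle$. By the cocycle relation,
\begin{equation}\label{eq.Fi}
\sum_i \sum_{g \in G} |F_i(gs) - F_i(g)|^2 = \|c_s\|^2 \quad\text{for all $s \in G$.}
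\end{equation}
So the affine extension of $F_i$ to the edges belongs to $\cD$. If $J$ is bounded, then $J_g = \pi(g)\xi - \xi$ for some $\xi \in \cH$. Hence $F_i(g) = \langle F_i',J_g \rangle$ has a limit $t_i$ as $g \to \infty$. By nonamenability, there are a finite $S \subset G$ and a constant $C$ such that $\|u\|^2 \leq C\sum_{s \in S}\|u(\,\cdot\,s) - u\|^2$ for all $u \in \ell^2(G)$. Apply this to the finitely supported functions $(|F_i - t_i| - \eps)_+$, let $\eps \to 0$ and sum over $i$. We get that $\sum_i \|F_i - t_i\|_{\ell^2(G)}^2 < +\infty$. By \eqref{eq.Fi}, $c$ is then bounded, contrary to our assumption.

Assume that a finite index subgroup $G_0 < G$ fixes $z = \lim_n J_{k_n} \in \Omega$. For every $g \in G$, the functions $V_{g,k_n}$ converge pointwise to a function $L_g \geq 0$ on $\cG$ with $L_g(g) = 0$ and $L_g' = z - J_g$. We have
$$L_g - L_e = V_{g,e} - L_e(g) \quad\text{and}\quad L_e(g) = \lim_n \langle J_{k_n},J_g \rangle = \lim_n V_{e,g}(k_n) \; .$$
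By \eqref{eq.max}, we get $|L_g - L_e| \leq R(e,g)$. For $t > 0$, the function $\xi_t = \exp(-tL_e) \, z$ belongs to $\cH$, by \eqref{eq.level} and Fatou's lemma. When $g \in G_0$, we have $\pi(g)z = z - J_g$ and $L_e(g^{-1}\,\cdot\,) = L_g$. Therefore,
$$\|\pi(g)\xi_t - \xi_t\| \leq \bigl(\exp(tR(e,g)) - 1\bigr) \|\xi_t\| + \|J_g\| \quad\text{for all $g \in G_0$.}$$
Since $G_0$ is nonamenable, $\pi|_{G_0}$ has no almost invariant unit vectors. So $\|\xi_t\|$ stays bounded as $t \to 0$, and $z \in \cH$. Then $J_g = z - \pi(g)z$ is bounded on $G_0$, and hence on $G$. This is absurd.
\end{proof}

\subsection{Three currents have a center}

For $\al,\be \in \cE$, define the continuous function $\Theta_{\al,\be} : \Omega^3 \to [0,+\infty)$ by
$$\Theta_{\al,\be}(z_0,z_1,z_2) = \bigl( (z_1-z_0)(\al) \, (z_2-z_0)(\be) - (z_2-z_0)(\al) \, (z_1-z_0)(\be) \bigr)^2 \; .$$
Three points of $\Omega$ are collinear if and only if all these functions vanish at them. The proof of the next lemma is modeled on the interaction estimates for conservation laws \cite{Gl65}; see also the determinant inequalities for divergence free tensors in \cite{Se18}.

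\begin{lemma}\label{lem.area}
For all $\al,\be \in \cE$, the function $\sum_{g \in G} \Theta_{g\al,g\be}$ is bounded on $\Omega^3$.
\end{lemma}
\begin{proof}
By Fatou's lemma, it suffices to give a uniform bound at the points $z_i = J_{k_i}$ with $k_0,k_1,k_2 \in G$. Put $u_i = V_{k_0,k_i}$ for $i=1,2$. For $(x,y) \in \cG \times \cG$, write
$$d_i = u_i(x) - u_i(y) \;\; , \quad a_i = u_i'(x) \;\; , \quad b_i = u_i'(y) \; .$$
Let $N>0$ be at least the diameter of $\al \cup \be$ for the path distance. Take an even $C^1$ function $\chi : \R \to [0,1]$ that equals $1$ on $[-N,N]$ and is supported in $[-2N,2N]$. Put $\psi(t) = -\int_t^{\infty}\chi$. Then $|\psi| \leq 4N$ and $\psi(t) = 0$ for $t \geq 2N$. Define $Q(x,y) = \chi(d_1)\psi(d_2)$ and
$$I_1 = \iint \partial_x Q \; a_2 \, b_1^2 \; dx \, dy \;\; , \qquad I_2 = \iint \partial_y Q \; b_1 \, a_1 \, a_2 \; dx \, dy \; .$$
Both integrals converge absolutely, because $u_i' \in \cH$ and
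$$\partial_x Q = \chi'(d_1)\psi(d_2) \, a_1 + \chi(d_1)\chi(d_2) \, a_2 \;\; , \qquad \partial_y Q = -\chi'(d_1)\psi(d_2) \, b_1 - \chi(d_1)\chi(d_2) \, b_2 \; .$$
In $I_1 + I_2$, the terms with $\chi'$ cancel. Using the symmetry in $x$ and $y$, we get
\begin{equation}\label{eq.interaction}
I_1 + I_2 = \iint \chi(d_1)\chi(d_2) \, (a_2^2 b_1^2 - a_1a_2b_1b_2) = \frac12 \iint \chi(d_1)\chi(d_2) \, (a_1b_2 - a_2b_1)^2 \; .
\end{equation}
In each variable, $Q$ belongs to $\cD$. By the defining property of $J$,
$$I_1 = \int (Q(k_2,y) - Q(k_0,y)) \, b_1^2 \, dy \;\; , \qquad I_2 = \int (Q(x,k_1) - Q(x,k_0)) \, a_1 a_2 \, dx \; .$$
Since $Q \neq 0$ forces $|d_1| \leq 2N$, it follows from \eqref{eq.level} that $|I_1| \leq 32N^2$.

When $y = k_0$, we have $d_2 = u_2(x) \geq 0$. When $y = k_1$, we have $d_2 - d_1 = V_{k_1,k_2}(x) \geq 0$. In both cases, $Q(x,y) \neq 0$ thus forces $|d_1| \leq 2N$ and $|d_2| \leq 2N$. By \eqref{eq.level} and the Cauchy-Schwarz inequality, the integral of $|a_1a_2|$ over these $x$ is at most $4N$. So also $|I_2| \leq 32N^2$.

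The sets $g\al \times g\be$, $g \in G$, are essentially disjoint. By \eqref{eq.max}, we have $\chi(d_1)\chi(d_2) = 1$ on each of them. Hence \eqref{eq.interaction} implies that $\sum_g \Theta_{g\al,g\be}(z_0,z_1,z_2)$ is at most $128N^2$ divided by the product of the lengths of $\al$ and $\be$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.boundary}}

Let $\Phi$ be an equivariant unital positive map with constant support. Write $\Phi(f)(x) = \int f \, dm_x$, where $x \mapsto m_x$ is an a.e.\ equivariant measurable map to the probability measures on $\Omega$. For every set $O$ in a countable base of the topology, either $m_x(O) = 0$ a.e.\ or $m_x(O) > 0$ a.e. So almost all $m_x$ have the same support $\Omega_0$, which is a nonempty compact $G$-invariant set.

If $\Omega_0$ were contained in an affine line, its at most two extreme points would form a finite invariant set, contradicting Lemma \ref{lem.no-finite}. So some $\Theta_{\al,\be}$ does not vanish on $\Omega_0^3$. Then
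$$\Psi(x) = \int_{\Omega^3} \Theta_{\al,\be} \; d(m_x \times m_x \times m_x)$$
is strictly positive a.e. By equivariance, $\Psi(g^{-1} \cdot x)$ is the integral of $\Theta_{g\al,g\be}$ against the same measure. By Lemma \ref{lem.area},
$$\int_X \Psi \, \sum_{g \in G} \om_g \; d\mu = \int_X \sum_{g \in G} \Psi(g \cdot x) \, d\mu(x) < +\infty \; .$$
Hence $\sum_g \om_g < +\infty$ a.e. \qed

\section{Bernoulli actions of nonamenable groups}

\begin{theorem}\label{thm.main}
Let $G$ be a countable nonamenable group and let $G \actson (X,\mu) = \prod_{g \in G}(X_0,\mu_g)$ be a nonsingular Bernoulli action satisfying \eqref{eq.bounded}, where $\mu_e$ is not a Dirac measure. Define $\delta(\mu)$ by \eqref{eq.phi} and \eqref{eq.delta}. The following statements are equivalent.
\begin{enumerate}
\item $\delta(\mu) > 1$.
\item The action is conservative.
\item The action is ergodic.
\item The action is weakly mixing.
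\item The action is nonamenable in the sense of Zimmer.
\end{enumerate}
If $\delta(\mu) \leq 1$, the action is dissipative.
\end{theorem}

The diagonal action on $X^m$ is a Bernoulli action with base $X_0^m$ and with Kakutani products $\vphi(g)^m$. Its exponent is $\delta(\mu)/m$, so that we get the following.

\begin{corollary}\label{cor.index}
In the setting of Theorem \ref{thm.main}, the diagonal action $G \actson (X^m,\mu^m)$ is weakly mixing if $m < \delta(\mu)$ and dissipative if $m \geq \delta(\mu)$.
\end{corollary}

Since $\mu$ is nonatomic, a dissipative action is not ergodic. It is also amenable. So to prove Theorem \ref{thm.main}, it suffices to prove dissipativity when $\delta(\mu) \leq 1$, and statements 2, 4 and 5 when $\delta(\mu) > 1$.

As in \cite{Be22}, we use the measures
$$\mu^{(t)} = \prod_{g \in G} \bigl((1-t)\mu_e + t\mu_g\bigr) \; .$$
There is a $t_0 > 1$ such that for all $t \in (0,t_0]$, the marginals satisfy \eqref{eq.bounded} with constant $2M$. The associated cocycle is $tc$. So the action on $(X,\mu^{(t)})$ is nonsingular and, by Lemma \ref{lem.quadratic}, its Kakutani products satisfy
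\begin{equation}\label{eq.phit}
C^{-1}t^2 \, \ell(g) \leq -\log\vphi^{(t)}(g) \leq Ct^2 \, \ell(g) \; .
\end{equation}

On a product probability space, denote by $E_h$ the conditional expectation that integrates out the coordinate $h$. A unital positive map $\Phi$ has constant support as soon as
\begin{equation}\label{eq.stable}
E_h(\Phi(f)) \leq C \, \Phi(f) \quad\text{for all $f \geq 0$ and $h \in G$.}
\end{equation}
Indeed, the zero set of $\Phi(f)$ then coincides a.e.\ with the zero set of $E_h(\Phi(f))$, for every $h$. It is thus a tail event.

\subsection{\boldmath Proof of Theorem \ref{thm.main} when $\delta(\mu) \leq 1$}\label{sec.critical}

Since $\delta(\mu)$ is finite, $c$ is unbounded. Take $\Omega$ as in Theorem \ref{thm.boundary} and fix $z \in \Omega$. Let $0 < t \leq 1$. By \eqref{eq.phit}, we have $\sum_g \vphi(g)\vphi^{(t)}(g) < +\infty$. So for $\mu \times \mu^{(t)}$-a.e.\ $(x,y)$, the sum $\sum_g (\om_g(x)\om_g^{(t)}(y))^{1/2}$ is finite and we can define the probability measure $P_{x,y}$ on $G$ by
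$$P_{x,y}(g) = \frac{\om_g(x) \, \om_g^{(t)}(y)}{\sum_{k \in G} \om_k(x) \, \om_k^{(t)}(y)} \; .$$
The identity $\om_{kg}(k \cdot x) = \om_k(k \cdot x)\,\om_g(x)$ gives $P_{k \cdot x,k \cdot y}(kg) = P_{x,y}(g)$. Define the unital positive maps
$$\Phi_t : C(\Omega) \to L^\infty(X,\mu) : \Phi_t(f)(x) = \int_X \sum_{g \in G} P_{x,y}(g) \, f(g \cdot z) \; d\mu^{(t)}(y) \; .$$
For all $k \in G$ and a.e.\ $x$, we have
$$|\Phi_t(f)(k \cdot x) - \Phi_t(f(k \,\cdot\,))(x)| \leq \|f\|_\infty \, \|k^{-1}\mu^{(t)} - \mu^{(t)}\|_1 \; .$$
The right hand side tends to $0$ as $t \to 0$, because $\vphi^{(t)}(k) \to 1$. So any pointwise weak$^*$ limit point $\Phi$ of $\Phi_t$, as $t \to 0$, is equivariant.

A change of one coordinate of $x$ multiplies $P_{x,y}(g)$ by at most $M^8$. So all $\Phi_t$ satisfy \eqref{eq.stable} with $C = M^8$, and hence so does $\Phi$. By Theorem \ref{thm.boundary}, the action is dissipative. \qed

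\subsection{\boldmath Proof of Theorem \ref{thm.main} when $\delta(\mu) > 1$}

The action is conservative by Lemma \ref{lem.quadratic}, Theorem \ref{thm.conservative} and the zero-one law. We have
$$1 - \exp(-D_{1/2}(g,k)) = \frac12 \int_{X_0} \frac{(f_g - f_k)^2}{(\sqrt{f_g} + \sqrt{f_k})^2} \, d\mu_e \leq 1 - M^{-1} \; .$$
Replacing $\mu$ by $\mu^{(t)}$ multiplies the integrand by a factor that tends to $1$ uniformly as $t \to 1$. The same then holds for $D_{1/2}$ and for $\ell$, so that $\delta(\mu^{(t)}) \to \delta(\mu)$. Fix $t \in (1,t_0]$ with $\delta(\mu^{(t)}) > 1$. Then also $G \actson (X,\mu^{(t)})$ is conservative.

We now use the resampling argument of \cite{AIM19,Be22}. Let $G \actson (B,\be)$ be the pmp Bernoulli action whose base consists of a coin that shows heads with probability $1/t$, together with an independent sample from $\mu_e$. Define $\Xi : X \times B \to X$ by letting $\Xi(x,b)_h$ be $x_h$ if the coin at $h$ shows heads, and the sample at $h$ otherwise. Then $\Xi$ is equivariant and maps $\mu^{(t)} \times \be$ to $\mu$.

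Let $G \actson (Y,\eta)$ be ergodic and pmp, and let $Q \in L^\infty(X \times Y,\mu \times \eta)$ be invariant. By \cite[Theorem 2.3]{SW81}, an invariant function for the product of a conservative action and a mixing pmp action does not depend on the second variable. The action on $(X \times Y,\mu^{(t)} \times \eta)$ is conservative. So $Q(\Xi(x,b),y)$ does not depend on $b$. Conditioning on tails at $h$ and varying the sample at $h$, we see that $Q$ does not depend on the coordinate $h$. This holds for all $h$, so that $Q \in 1 \otimes L^\infty(Y)$. Hence $Q$ is constant, and the action is weakly mixing.

Finally assume that $G \actson (X,\mu)$ is amenable. If $c$ is bounded, it is inner and $\sum_g \|f_g - f\|^2 < +\infty$ for some probability density $f$ with values in $[M^{-1},M]$. By \cite{Ka48}, $\mu$ is then equivalent to an invariant probability measure, which contradicts the nonamenability of $G$. So $c$ is unbounded and we can take $\Omega$ as in Theorem \ref{thm.boundary}. The fixed point property \cite{Zi78} provides an equivariant unital positive map $\Phi_0 : C(\Omega) \to L^\infty(X,\mu)$. Then
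$$\Phi : C(\Omega) \to L^\infty(X,\mu^{(t)}) : \Phi(f)(x) = \int_B \Phi_0(f)(\Xi(x,b)) \, d\be(b)$$
is equivariant as well. For $f \geq 0$, let $\Psi_h(x)$ be the same integral, conditioned on tails at $h$. We have $\Phi(f) \geq (1-1/t)\Psi_h$, while $E_h(\Phi(f)) \leq M\Psi_h$ because $\mu_h \leq M\mu_e$. So \eqref{eq.stable} holds. By Theorem \ref{thm.boundary}, the action on $(X,\mu^{(t)})$ is dissipative, which is absurd. \qed

\section{Nonsingular Gaussian actions}

Let $\al_g(\xi) = \pi(g)\xi + b_g$ be an affine isometric action of $G$ on a separable real Hilbert space $\cH$. For $t > 0$, the nonsingular Gaussian action $\widehat\al^t$ of \cite{AIM19} is given by $g \cdot x = \pi(g)x + tb_g$ on the Gaussian probability space of $\cH$. We have
$$\om_g(x) = \exp\bigl(t\langle x,b_g \rangle - t^2\|b_g\|^2/2\bigr) \quad\text{and}\quad \int \sqrt{\om_g} = \exp(-t^2\|b_g\|^2/8) \; .$$
Let $\delta(\al)$ be the infimum of all $s>0$ with $\sum_g \exp(-s\|b_g\|^2) < +\infty$. By \cite[Theorem B]{AIM19}, there is a $\tdiss(\al)$ between $\sqrt{2\delta(\al)}$ and $2\sqrt{2\delta(\al)}$ such that $\widehat\al^t$ is conservative for $t < \tdiss(\al)$ and dissipative for $t > \tdiss(\al)$. It is also shown in \cite{AIM19} that $\delta(\al) > 0$ when $G$ is nonamenable.

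\begin{theorem}\label{thm.gaussian}
Let $G$ be a countable nonamenable group and assume that $\pi$ is contained in a multiple of the regular representation.
\begin{enumerate}
\item We have $\tdiss(\al) = 2\sqrt{2\delta(\al)}$.
\item The action $\widehat\al^t$ is nonamenable for all $0 < t < \tdiss(\al)$.
\item If $\delta(\al) < +\infty$ and if the vectors $\xi$ with $\sup_g |\langle \xi,b_g \rangle| < +\infty$ are dense in $\cH$, then $\widehat\al^t$ is dissipative at $t = \tdiss(\al)$.
\end{enumerate}
\end{theorem}

The theorem applies to a nonelementary discrete group of automorphisms of a locally finite tree, acting on the Hilbert space spanned by the edges. Indeed, the edge stabilizers are finite and each edge has bounded scalar products with the $b_g$. So in \cite[Theorem A]{AIM19}, the action at a finite critical value is always dissipative.

\begin{proof}
1. Enlarging $\cH$ to $\ell^2(G,K)$ does not change the joint law of the $\om_g$. Put $f_h = t\,b_{h^{-1}}(e) \in K$, so that $t\,b_g(h) = f_{g^{-1}h} - f_h$. After translating the coordinate $h$ by $f_h$, the action becomes the Bernoulli action whose marginal $\mu_h$ is the standard Gaussian measure of $K$ centered at $f_h$. Here $D_\theta(g,k) = \frac12\theta(1-\theta)\|f_g - f_k\|^2$, so that the family is quadratic. Since $\delta(\mu) = 8\delta(\al)/t^2$, Theorem \ref{thm.conservative} says that $\widehat\al^t$ is not dissipative when $t < 2\sqrt{2\delta(\al)}$.

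2. If $b$ is bounded, there is an equivalent invariant probability measure and the statement is clear. Otherwise, take $\Omega$ as in Theorem \ref{thm.boundary}. Assume that $\widehat\al^t$ is amenable and let $\Phi_0$ be an equivariant unital positive map on $C(\Omega)$ for this action. Take $t < t' < \tdiss(\al)$ and put $a = t/t'$. Averaging over an independent Gaussian $y$, the map
$$\Phi(f)(x) = \E_y \, \Phi_0(f)\bigl(ax + \sqrt{1-a^2} \; y\bigr)$$
is equivariant for $\widehat\al^{t'}$. It has constant support, because this Ornstein-Uhlenbeck operator sends nonzero positive functions to a.e.\ strictly positive functions \cite{Bo82}. So $\widehat\al^{t'}$ is dissipative, which is absurd.

3. Construct $\Phi$ as in Section \ref{sec.critical}, with the auxiliary actions $\widehat\al^\eps$, $\eps \to 0$. This is possible because $\sum_g \exp(-(t^2+\eps^2)\|b_g\|^2/8) < +\infty$. If $\sup_g |\langle \xi,b_g \rangle| = A < +\infty$, translating $x$ by $\xi$ multiplies $P_{x,y}(g)$ by at most $e^{2tA}$. So for $f \geq 0$, the zero set of $\Phi(f)$ is invariant under translation by a dense subspace of $\cH$. These translations act ergodically on the Gaussian space. Hence $\Phi$ has constant support and Theorem \ref{thm.boundary} applies.
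\end{proof}

\section{Examples}

\begin{example}\label{ex.free}
In \cite[Proposition 7.5]{VW17}, one takes $G = \F_2 = \langle a,b \rangle$ and lets $\mu_g(0)$ be $3/5$ if the last letter of $g$ is $a$, be $2/5$ if it is $b$, and be $1/2$ otherwise. It is shown there that the action is ergodic and that its $m$-th power is dissipative for $m \geq 220$.

The nontrivial factors of $\vphi(g)$ are indexed by the vertices of the geodesic from $e$ to $g$. Put $A = \sqrt{3/10} + \sqrt{1/5}$ and $B = 2\sqrt{6}/5$. An interior vertex contributes $A$ if its two adjacent letters have the same sign, $B$ if a positive letter is followed by a negative one, and $1$ otherwise. So the convergence of $\sum_g \vphi(g)^s$ is governed by the matrix
$$\begin{pmatrix} 2A^s & B^s \\ 1 & 2A^s \end{pmatrix} \; ,$$
and $\delta(\mu)$ is the solution of $2A^s + B^{s/2} = 1$. The left hand side is approximately $1.002$ at $s = 173$ and $0.996$ at $s = 174$. By Corollary \ref{cor.index}, the $m$-th power is weakly mixing for $m \leq 173$ and dissipative for $m \geq 174$.
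\end{example}

\begin{example}\label{ex.Z}
The criterion fails for $G = \Z$. Take the $20$-th diagonal power $(X,\mu)$ of the shift in \cite[Corollary 6.3]{VW17}, whose marginals give $0$ the mass $1/2 + a_j$, with $a_j = 1/(6\sqrt{j})$ for $j \geq 1$ and $a_j = 0$ for $j \leq 0$. The proof of that corollary and \cite[Lemma 5.4]{VW17} give $\vphi(k) \geq (e|k|)^{-2/3}$ for $|k| \geq 2$. So $\delta(\mu) \geq 3/2$.

Put $\Sigma_N(x) = \sum_{i=1}^{20}\sum_{j=1}^N a_j(1/2 - x_{ij})$. Its mean is $V_N = 20\sum_{j=1}^N a_j^2 \sim \frac59\log N$, and $\Sigma_N/V_N \to 1$ a.e.\ by the strong law of large numbers. So for large $N_0$, the set $\cU$ on which $\Sigma_N \geq 0.99\,V_N$ for all $N \geq N_0$ has positive measure. Under the translate $k\mu$, and with $N = \lfloor |k|/2 \rfloor$, the mean of $\Sigma_N$ is at most $2$. By Hoeffding's inequality, $(k\mu)(\cU) \leq \exp(-1.9\,V_N)$ for large $|k|$. This is summable in $k$. So $\sum_k \om_k < +\infty$ a.e.\ on $\cU$, and the action is dissipative.
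\end{example}

\begin{example}\label{ex.unbounded}
The criterion fails without \eqref{eq.bounded}. Let $G$ be freely generated by $a_1,a_2,\ldots$ and let $X_0 = \{0,1,2,\ldots\}$. Define $\sigma \in X_0^G$ by $\sigma_h = n$ if the last letter of $h$ is $a_n$, and $\sigma_h = 0$ otherwise. Choose $p_h \in (0,1)$ with $\sum_h p_h < +\infty$, let $\nu(n)$ be proportional to $(n+2)^{-1}\log^{-2}(n+2)$ and put $\mu_h = (1-p_h)\delta_{\sigma_h} + p_h\nu$.

The measure $\mu$ is purely atomic and its atoms are the finite modifications of $\sigma$. The points $g \cdot \sigma$ and $\sigma$ differ in at least $|g|/2$ and at most $|g|+1$ coordinates. So $G$ permutes the atoms freely and the action is dissipative. On the other hand, $a_n \cdot \sigma$ and $\sigma$ only differ at $a_n$, which gives $\vphi(a_n) \geq \eps\sqrt{\nu(n)}$ for some $\eps > 0$. Hence $\delta(\mu) \geq 2$. The product with a pmp Bernoulli action is a nonatomic example.
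\end{example}

\end{document}
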